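\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\avg}{\frac{1}{|F|}\sum_{z\in F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
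\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A Thouless-type formula for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a real reductive group with maximal compact subgroup $K$. We prove that for every $K$-invariant probability measure on $G$ with finite first moment, the mean Jordan projection dominates the Lyapunov vector of the random walk. This extends the Dedieu--Shub inequality between mean and random exponents, with no loss in the constant, to the symplectic, pseudo-orthogonal, pseudo-unitary and exceptional groups, in every representation. The comparison holds at the level of distributions, in the form of a martingale coupling. It follows from an exact formula for the law of the Jordan projection along a coset $Kg$, in which, as in the Thouless formula, the elliptic and the hyperbolic contributions determine each other.
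\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements}\label{intro}

A probability measure $\mu$ on a matrix group has two families of exponents. One may draw a single matrix, iterate it, and average the logarithms of the moduli of its eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$. Or one may draw a new matrix at each step, which gives the random Lyapunov exponents $r_1\ge r_2\ge\cdots$. Dedieu and Shub~\cite{DS} proved that for unitarily invariant measures on $\GL_n(\C)$,
\begin{equation}\label{DS}
\int\sum_{i\le j}\log|\lambda_i(g)|\,d\mu(g)\ \ge\ r_1+\cdots+r_j,\qquad 1\le j\le n .
\end{equation}
This inequality is the linear model for a program of Burns, Pugh, Shub and Wilkinson~\cite{BPSW}: to find positive exponents in a rich family of conservative systems by comparison with random compositions. It was asked in~\cite{BPSW,DS} what remains of~\eqref{DS} over the reals, and Ledrappier, Shub, Sim\'o and Wilkinson~\cite{LSSW} point out that it is not known for which measures the inequality holds.

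For $\SL_2(\R)$ it is an equality~\cite{DS,AB}. For $\GL_n(\R)$, weaker forms with a factor depending on the dimension were obtained by Rivin~\cite{Ri} when $j=1$, and by Armentano, Chinta, Sahi and Shub~\cite{ACSS} for all $j$, with the factor $\binom nj^{-1}$. Paik's survey~\cite{Pa} places the subject in the setting of a general group with a compact subgroup. For the other real groups of higher rank, among them the symplectic group of Hamiltonian dynamics, the only result we know is Sadel's formula~\cite{Sa}. It concerns pseudo-unitary and symplectic groups, and only the sum of all the nonnegative exponents.

The difficulty is that the proof of~\eqref{DS} counts invariant flags, and a real matrix may have none. In $\Sp_{2n}(\R)$ there is even an open set of elliptic matrices, all of whose exponents vanish.

In this paper we prove~\eqref{DS} for every real reductive group and every representation. The proof has a parallel in the dynamical Thouless formula of Bezerra, Cai, Duarte, Freijo and Klein~\cite{BCDFK}. For an affine family of $2\times2$ cocycles which winds in one direction, they show that the Lyapunov exponent is, up to a constant, the logarithmic potential of the rotation measure. Winding makes every crossing of a given line count with the same sign, so a geometric count becomes a statement about a polynomial. Potential theory then ties the hyperbolic quantity to the elliptic one.

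The simplest winding family is $R_\theta g$, a coset of the rotation group in $\SL_2(\R)$. We work along a coset $Kg$ in an arbitrary reductive group. We count only crossings at attracting fixed points. These all have the same sign, so their Jacobian is a polynomial, in fact a virtual character. Averages of characters are known, and this determines the contribution of the elliptic elements from that of the others. A maximum principle then gives the inequality. This scheme resembles that of~\cite{BCDFK}, but we do not invoke the theorem proved there.

\subsection{The main assumptions}

\begin{assumption}[Reductive group]\label{A1}
$G$ is an open subgroup of $\bG(\R)$, where $\bG$ is a connected reductive algebraic group defined over $\R$.
\end{assumption}

This covers $\Sp_{2n}(\R)$, $\mathrm{SO}_0(p,q)$, $\mathrm U(p,q)$, $\Sp(p,q)$, $\mathrm{SO}^*(2n)$, the general linear groups, the complex reductive groups and the exceptional groups. Our statements also hold for every connected semisimple Lie group with finite center, since they depend only on the adjoint group.

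We use the standard structure theory~\cite{Kn}. Fix an Iwasawa decomposition $G=KAN$, and let $dk$ be the Haar probability measure on $K$. Let $\fa$ be the Lie algebra of $A$, $\Sigma$ the set of restricted roots, $W$ its Weyl group and $C_0\subset\fa$ the open positive chamber. We identify $\fa$ with its dual by means of an invariant bilinear form on $\fg$ which is positive definite on $\fa$. There are three projections from $G$ to $\fa$:
\begin{itemize}
\item the \emph{Iwasawa projection} $H(g)$, defined by $g\in Ke^{H(g)}N$;
\item the \emph{Cartan projection} $\kappa(g)\in\overline{C_0}$, defined by $g\in Ke^{\kappa(g)}K$;
\item the \emph{Jordan projection} $\lambda(g)=\lim_n\frac1n\kappa(g^n)\in\overline{C_0}$.
\end{itemize}
For matrices they list the logarithms of the diagonal entries in the $QR$ decomposition, of the singular values, and of the moduli of the eigenvalues. All three are continuous.

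\begin{assumption}[Invariance]\label{A2}
$\mu$ is a probability measure on $G$, invariant under left multiplication by $K$.
\end{assumption}

\begin{assumption}[Integrability]\label{A3}
$\int|\kappa(g)|\,d\mu(g)<\infty$.
\end{assumption}

If $g_1,g_2,\dots$ are independent with law $\mu$, then $\frac1n\kappa(g_n\cdots g_1)$ converges almost surely to a constant $\br(\mu)\in\overline{C_0}$, the \emph{Lyapunov vector}.

\subsection{Statements}

The main result concerns a single coset.

\begin{theorem}\label{main}
Under Assumption~\ref{A1}, for every $g\in G$ and every concave function $h\colon\fa\to\R$,
\begin{equation}\label{mainineq}
\int_K\max_{w\in W}h\bigl(w\lambda(kg)\bigr)\,dk\ \ge\ \int_Kh\bigl(H(gk)\bigr)\,dk .
\end{equation}
\end{theorem}

Affine functions $h$ give the comparison of exponents.

\begin{theorem}\label{random}
Under Assumptions~\ref{A1}--\ref{A3}, for every convex $W$-invariant function $\varphi\colon\fa\to\R$,
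\[
\int_G\varphi(\lambda(g))\,d\mu(g)\ \ge\ \varphi(\br(\mu)).
\]
In particular $\ip{\chi}{\int\lambda\,d\mu}\ge\ip{\chi}{\br(\mu)}$ for every $\chi\in\overline{C_0}$.
\end{theorem}

\begin{corollary}\label{reps}
Under Assumptions~\ref{A1}--\ref{A3}, let $\pi$ be any finite dimensional algebraic representation of $\bG$. Then $\pi_*\mu$ satisfies~\eqref{DS} for all $j$. In particular, \eqref{DS} holds for every $\mathrm U(n)$-invariant probability measure on $\Sp_{2n}(\R)$ with finite first moment.
\end{corollary}

Note that $\pi(K)$ may be a very small subgroup of the orthogonal or unitary group of the representation space. Nonlinear functions $h$ compare the two distributions, and not only their means.

\begin{corollary}\label{coupling}
For every $g\in G$ there are $\fa$-valued random variables $Y,Z$ such that the $W$-conjugate of $Y$ in $\overline{C_0}$ is distributed as $\lambda(kg)$, $Z$ is distributed as $H(gk)$, and $\mathbb E[Z\mid Y]=Y$.
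\end{corollary}

The constant $1$ in these inequalities cannot be improved.

\begin{proposition}\label{rankone}
Let $G$ be connected and semisimple with $\fa=\R$ and $C_0=(0,\infty)$, and let $g\in G$. If $G/K$ has even dimension, then $\int_K\lambda(kg)\,dk=\int_KH(gk)\,dk$. If $G/K$ has odd dimension, then $\lambda(kg)$ and $|H(gk)|$ have the same law.
\end{proposition}

Thus the mean translation length equals the drift on real hyperbolic spaces of even dimension, and on the complex, quaternionic and octonionic ones. The complex case also follows from~\cite{Sa}.

All these results rest on Theorem~\ref{formula}. It expresses the law of $\lambda(kg)$ as the image of the law of $H(gk)$ under an explicit signed kernel, which depends only on the root system and on the parities of the root multiplicities.

\begin{remark}
Our results concern the iterates of one group element. We make no claim about nonconstant cocycles, and we do not construct Dedieu--Shub measures on flag manifolds in the sense of~\cite{Pa}.
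\end{remark}

Several ingredients are due to others. Counting fixed flags with the area formula is the method of~\cite{DS}, and expanding the Jacobian in characters is the method of~\cite{ACSS}. The recursion in Proposition~\ref{wall} is the one satisfied by the stable discrete series constants of Harish-Chandra and Herb; see Goresky, Kottwitz and MacPherson~\cite{GKM}. Brownian motion with drift in a Weyl chamber is a classical tool for exponential sums over $W$; see~\cite{BBO}. As far as we know, Theorem~\ref{formula} and the positivity statement in Proposition~\ref{positivity} are new.

Section~\ref{walls} constructs the kernel and proves its positivity property, using Euclidean geometry only. Section~\ref{proof} identifies it with the law of the Jordan projection and proves Theorem~\ref{main}. The other statements are derived in Section~\ref{applications}. Two facts about characters are proved in the Appendix.

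\section{The wall-crossing property}\label{walls}

In this section $\fa$ is any Euclidean space. Hyperplanes pass through the origin, $s_E$ is the orthogonal reflection in a hyperplane $E$, and $t_X$ is the orthogonal projection of $t$ on a subspace $X$.

\subsection{General properties}

\begin{definition}
A \emph{marked arrangement} is a pair $(\cH,\cR)$ of finite sets of hyperplanes such that $\cR\subset\cH$ and $s_E\cR=\cR$ for all $E\in\cR$.
\end{definition}

A \emph{flat} is an intersection of members of $\cH$, the space $\fa$ included. The smallest flat is denoted by $X_0$. A \emph{chamber} is a connected component of the complement of $\bigcup\cH$, and $\cR$-chambers are defined likewise. We use two derived marked arrangements.
\begin{itemize}
\item For a flat $X$, $(\cH_X,\cR_X)$ consists of the hyperplanes that contain $X$.
\item For $E\in\cR$, $(\cH^E,\cR^E)$ is the arrangement in $E$ formed by the intersections $E\cap E'$, where $E'$ belongs to $\cH$ (resp.\ $\cR$) and its normal is orthogonal to that of $E$.
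\end{itemize}
The flats of both are flats of $\cH$.

A point $t$ is \emph{generic} if $t_X\notin E$ whenever $X$ is a flat, $E\in\cH$ and $X\not\subset E$. This excludes finitely many hyperplanes. If $t$ is generic, the points $t_X$ are pairwise distinct, $t$ is generic for $\cH_X$, and $t_E$ is generic for $\cH^E$.

For a chamber $C$ and $x\in\fa$, let $\sigma(C,x)=(-1)^p$, where $p$ is the number of hyperplanes of $\cR$ that strictly separate $x$ from $C$. Note that $\sigma(C,x)=1$ for $x\in X_0$.

\begin{definition}\label{kernel}
For a chamber $C$ and a generic $t$, define by induction on $|\cH|$ the signed measure
\[
\Lambda(C,t):=\sum_{X\text{ flat}}\sigma(C,t_X)\,c_X(C,t)\,\delta_{t_X}.
\]
For $X\ne X_0$, the integer $c_X(C,t)$ is the mass given to $t_X$ by the measure attached to $(\cH_X,\cR_X)$, the point $t$ and the $\cH_X$-chamber containing $C$. The integer $c_{X_0}(C,t)$ is chosen so that $\Lambda(C,t)$ has total mass $1$.
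\end{definition}

Thus $c_\fa=1$, and the construction commutes with isometries. For example, if $\fa=\R$, $\cH=\cR=\{\{0\}\}$ and $C=(0,\infty)$, then
\begin{equation}\label{rank1}
\Lambda(C,t)=\delta_t\quad(t>0),\qquad\Lambda(C,t)=2\delta_0-\delta_t\quad(t<0).
\end{equation}

\begin{proposition}\label{wall}
Let $t$ be generic, and let $C,C'$ be chambers with a common wall in the hyperplane $E$.
\begin{enumerate}
\item If $t\in C$, then $\Lambda(C,t)=\delta_t$. This also holds when $\cH=\emptyset$.
\item If $E\notin\cR$, then $\Lambda(C,t)=\Lambda(C',t)$.
\item If $E\in\cR$, then
\[
\Lambda(C,t)+\Lambda(C',t)=2\,\Lambda^E(C^E,t_E),
\]
where $\Lambda^E$ is attached to $(\cH^E,\cR^E)$, and $C^E$ is the chamber of $\cH^E$ containing the interior of the common wall.
\end{enumerate}
\end{proposition}

\begin{proof}
We argue by induction on $|\cH|$. In each identity, both sides have the same total mass and are carried by the points $t_X$. So it suffices to compare the masses at $t_X$ for $X\neq X_0$, and for such $X$ the proposition is known for $(\cH_X,\cR_X)$. The chambers $C,C'$ lie in the same $\cH_X$-chamber if $X\not\subset E$, and in $\cH_X$-chambers adjacent along $E$ if $X\subset E$.

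For (1), induction gives $c_X(C,t)=0$ for $X\ne\fa,X_0$, and the mass at $t$ is $1$. For (2), we have $c_X(C,t)=c_X(C',t)$ and $\sigma(C,t_X)=\sigma(C',t_X)$.

For (3), suppose first that $X\not\subset E$. Then $c_X(C,t)=c_X(C',t)$, and $\sigma(C,t_X)=-\sigma(C',t_X)$ because $t_X\notin E$. So both sides vanish at $t_X$.

Suppose now that $X\subset E$, and let $y$ be an interior point of the common wall. A hyperplane $E'\in\cR\setminus\{E\}$ separates $t_X$ from $C$, or from $C'$, exactly when it separates $t_X$ from $y$. Both points are fixed by $s_E$. Hence the separating hyperplanes whose normal is not orthogonal to that of $E$ come in pairs $E'\ne s_EE'$, and
\[
\sigma(C,t_X)=\sigma(C',t_X)=\sigma^E(C^E,t_X),
\]
where $\sigma^E$ is the sign attached to $\cR^E$. By induction, $c_X(C,t)+c_X(C',t)$ is twice the mass at $t_X$ of the measure attached to $((\cH_X)^E,(\cR_X)^E)$. This arrangement consists of the members of $(\cH^E,\cR^E)$ that contain $X$. So that mass is the coefficient $c_X$ of $\Lambda^E(C^E,t_E)$ if $X$ is a flat of $\cH^E$, and it is zero otherwise. In both cases the two sides of (3) agree at $t_X$.
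\end{proof}

By (2), $\Lambda(C,t)$ depends only on the $\cR$-chamber $D$ containing $C$, and we also denote it by $\Lambda(D,t)$. Items (1) and (3) then hold for $\cR$-chambers.

\subsection{A maximum principle}

Let $U$ be the group generated by the reflections $s_E$, $E\in\cR$. It is a finite reflection group whose mirrors are the members of $\cR$, and it acts simply transitively on the $\cR$-chambers. The stabilizer $U^E$ of a normal vector of $E\in\cR$ is generated by the reflections it contains, so it is the corresponding group for $\cR^E$. See~\cite[Chapter 1]{Hu}.

The measures $\Lambda(D,t)$ are signed. The next result shows that suitable exponential averages of them nevertheless satisfy a Jensen-type inequality.

\begin{proposition}\label{positivity}
Let $t$ be generic and let $D$ be an $\cR$-chamber. Let $h,f\colon\fa\to\R$, with $h$ concave and $f(x)\ge h(ux)$ for all $u\in U$ and $x\in\fa$. Then for every $\xi\in\overline D$,
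\[
S(\xi):=\sum_{u\in U}e^{\ip{u\xi}{t}}\Bigl[\int f\,d\Lambda(uD,t)-h(u^{-1}t)\Bigr]\ \ge\ 0 .
\]
\end{proposition}

\begin{proof}
If $\cR=\emptyset$, then $S(\xi)=e^{\ip\xi t}(f(t)-h(t))\ge0$. In general we argue by induction on $\dim\fa$.

\emph{Boundary values.} Let $\xi$ lie in a closed wall of $D$, contained in $E\in\cR$, and put $s=s_E$. The terms $u$ and $us$ carry the same weight $e^{\ip{u\xi}{t}}=e^{\ip{u\xi}{t_{uE}}}$. By Proposition~\ref{wall}(3) and the concavity of $h$,
\begin{gather*}
\Lambda(uD,t)+\Lambda(usD,t)=2\Lambda^{uE}(uD^E,t_{uE}),\\
h(u^{-1}t)+h(su^{-1}t)\le2h(u^{-1}t_{uE}).
\end{gather*}
Therefore
\[
S(\xi)\ge\sum_{u\in U}e^{\ip{u\xi}{t_{uE}}}\Bigl[\int f\,d\Lambda^{uE}(uD^E,t_{uE})-h(u^{-1}t_{uE})\Bigr].
\]
Split the sum into cosets $u_0U^E=U^{u_0E}u_0$. The sum over one coset is the quantity $S$ for the arrangement $(\cH^{u_0E},\cR^{u_0E})$, with the generic point $t_{u_0E}$, the chamber $u_0D^E$, the point $u_0\xi$ in its closure, and the restrictions to $u_0E$ of $h\circ u_0^{-1}$ and $f$. It is nonnegative by induction. So $S\ge0$ on $\partial D$.

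\emph{Interior values.} Write $S(\xi)=\sum_ua_ue^{\ip{\xi}{u^{-1}t}}$. Let $u_*$ be the element with $t^+:=u_*^{-1}t\in D$. By Proposition~\ref{wall}(1), $a_{u_*}=f(t)-h(t^+)\ge0$. Put $y_u:=u^{-1}t-t^+$ and
\[
v(\xi):=e^{-\ip{\xi}{t^+}}S(\xi)=a_{u_*}+\sum_{u\ne u_*}a_ue^{\ip{\xi}{y_u}}.
\]
We have $\ip{\xi}{y_u}\le0$ on $\overline D$, so $v$ is bounded there. Since $|t^++y_u|=|t^+|$,
\begin{equation}\label{harm}
\ip{t^+}{y_u}=-\tfrac12|y_u|^2<0\qquad(u\ne u_*).
\end{equation}
Hence $\frac12\Delta v+\ip{t^+}{\nabla v}=0$.

Let $B_r$ be a Brownian motion with drift $t^+$ started at $\xi\in D$, and let $\tau$ be its exit time from $D$. Then $v(B_{r\wedge\tau})$ is a bounded martingale. Almost surely $B_r/r\to t^+$, so $v(B_r)\to a_{u_*}$ by~\eqref{harm}. We obtain the Poisson representation
\[
v(\xi)=a_{u_*}\,\mathbb P(\tau=\infty)+\mathbb E\bigl[v(B_\tau);\,\tau<\infty\bigr],
\]
in which both terms are nonnegative.
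\end{proof}

\section{Proof of the main theorem}\label{proof}

\subsection{Preliminaries}

Let $d_\alpha=\dim\fg_\alpha$ and $\rho=\frac12\sum_{\alpha>0}d_\alpha\alpha$, and let $\bar\fn=\bigoplus_{\alpha>0}\fg_{-\alpha}$. Let $M$ be the centralizer of $\fa$ in $K$, and $M^0$ its identity component. Let $\mathbf A$ be the maximal split torus with Lie algebra $\fa$, and put
\[
F:=\{z\in\mathbf A(\R)\cap G:\ z^2=1\}.
\]
This is a finite central subgroup of $M$, on which $W$ acts. Each $z\in F$ acts on $\fg_\alpha$ by a sign $\alpha(z)=\pm1$.

A standard parabolic subgroup is written $P=LN_P$. Its Levi factor $L$ satisfies Assumption~\ref{A1}, with the same $A$, $M$ and $F$, and with maximal compact subgroup $K_L=K\cap L$. We write $H_L$, $\lambda_L$, $\rho^L$, $C_0^L$ for the objects attached to $L$, and $\bar\fn_P$ for the opposite nilradical. Let $\fa_L$ be the common kernel of the roots of $L$, and let $\fa_L^+\subset\fa_L$ be the cone on which the roots of $N_P$ are positive. The cones $\fa_L^+$ partition $\overline{C_0}$, and $\rho-\rho^L\in\fa_L$. We abbreviate $t_{\fa_L}$ to $t_L$. For $\ell\in L$, the vectors $H_L(\ell)$ and $\lambda_L(\ell)$ have the same projection on $\fa_L$, and this projection is constant on $K_L\ell K_L$.

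We use three known facts.
\begin{enumerate}
\item[(F1)] $M=M^0F$. This is Matsumoto's theorem~\cite[14.4]{BT}, applied to the centralizer of $\mathbf A$.
\item[(F2)] For every $g\in G$, the measure $\omega_g$ on $\fa$ defined by
\[
\int\phi\,d\omega_g:=\int_K\phi(H(gk))\,e^{-\ip{\rho}{H(gk)}}\,dk
\]
is $W$-invariant. This is Harish-Chandra's functional equation for spherical functions~\cite[Chapter IV, Theorem 4.3]{He}.
\item[(F3)] An element $\gamma\in G$ has an attracting fixed point in $G/P$, that is, one where the derivative has spectral radius less than $1$, if and only if all roots of $N_P$ are positive on $\lambda(\gamma)$. Such a point is unique~\cite[Sections 2--3]{GGKW}.
\end{enumerate}

Let $\cH$ be the set of root hyperplanes. For $z\in F$ and $E\in\cH$ set
\[
\varepsilon_z(E):=\prod_{\alpha>0,\ \ker\alpha=E}(-\alpha(z))^{d_\alpha},\qquad
\cR_z:=\{E\in\cH:\ \varepsilon_z(E)=-1\}.
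\]
Clearly $w\cR_z=\cR_{wz}$. If $E\in\cR_z$, then $E=\ker\alpha$ for a root with $\alpha(z)=1$. Since $s_E\beta-\beta\in\mathbb Z\alpha$ for every root $\beta$, the elements $z$ and $s_Ez$ give the same signs. So $s_E\cR_z=\cR_z$, and $(\cH,\cR_z)$ is a marked arrangement. We denote its objects by $\Lambda_z$, $c^z_X$ and $\sigma_z$. The marked arrangement of $L$ is $(\cH_{\fa_L},(\cR_z)_{\fa_L})$.

\subsection{Numerators of characters}

A \emph{virtual character} is an integer combination of characters of algebraic representations of $\bG(\C)$. For a virtual character $\Theta$, $z\in F$ and $t\in\fa$, define
\[
J_\Theta(z,t):=e^{\ip\rho t}\int_{M^0}\Theta(mze^t)\,\det\bigl(I-\Ad(mze^t)|_{\bar\fn}\bigr)\,dm .
\]
As a function of $t$ this is a finite sum of exponentials $e^{\ip\xi t}$. For a chamber $C$, let $J_\Theta^C$ be the sum of the terms with $\xi\in C$, and put $J^+_\Theta:=J_\Theta^{C_0}$.

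\begin{lemma}\label{numerator}
Let $\Theta$ be a virtual character.
\begin{enumerate}
\item $J_\Theta=\sum_CJ^C_\Theta$. If $\Theta=1$, then $J^+_\Theta(z,t)=e^{\ip\rho t}$.
\item For every $g\in G$,
\[
\int_K\Theta(kg)\,dk=\int\avg J^+_\Theta(z,t)\,d\omega_g(t).
\]
\item For $w\in W$, $J_\Theta^{wC_0}(wz,wt)=(-1)^pJ^+_\Theta(z,t)$, where $p$ is the number of hyperplanes of $\cR_z$ that separate $C_0$ from $w^{-1}C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) follow by linearity from Lemmas~\ref{spherical} and~\ref{kostant} in the Appendix, together with (F1).

For (3), conjugation by a representative of $w$ shows that $J_\Theta(wz,wt)$ is given by the formula for $J_\Theta(z,t)$, with $\rho$ and $\bar\fn$ computed for the chamber $w^{-1}C_0$. Let $\alpha$ be positive on $C_0$ and negative on $w^{-1}C_0$, and let $T=\Ad(mze^t)|_{\fg_\alpha}$. The spaces $\fg_{\pm\alpha}$ are dual. So the change of chamber replaces the factor $e^{d_\alpha\alpha(t)/2}\det(I-T^{-1})$ by $e^{-d_\alpha\alpha(t)/2}\det(I-T)$. As $M^0$ is compact and connected, $\det T=\alpha(z)^{d_\alpha}e^{d_\alpha\alpha(t)}$, and the ratio of the two factors is $(-\alpha(z))^{d_\alpha}$. Hence $J_\Theta(wz,wt)=(-1)^pJ_\Theta(z,t)$. Now compare the terms whose exponents, as functions of $t$, lie in $C_0$.
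\end{proof}

\subsection{Counting crossings}

Let $P=LN_P$ be standard. If $\gamma\in G$ fixes $x=kP$, with $k\in K$, let $\ell(\gamma,x)\in L$ be the Levi component of $k^{-1}\gamma k$. It is defined up to conjugation by $K_L$. For $g\in G$ and $k\in K$ write $gk=k'\ell_kn$, with $k'\in K$, $\ell_k\in L$ and $n\in N_P$. Then $\ell_k$ is defined up to left multiplication by $K_L$, and
\begin{equation}\label{trans}
H(gkv)=H_L(\ell_kv)\qquad(v\in K_L).
\end{equation}

\begin{lemma}\label{crossing}
For every Borel class function $\psi\ge0$ on $L$,
\[
\int_K\sum_{x:\,ugx=x}\psi(\ell(ug,x))\,du=\int_K\int_{K_L}\psi(v\ell_k)\,\bigl|\det\bigl(I-\Ad(v\ell_k)|_{\bar\fn_P}\bigr)\bigr|\,dv\,dk .
\]
\end{lemma}

\begin{proof}
Give $K$ a bi-invariant metric and $\mathcal X=G/P=K/K_L$ the quotient metric, so that $\vol K=\vol\mathcal X\cdot\vol K_L$. The set $\mathcal Y=\{(u,x)\in K\times\mathcal X:ugx=x\}$ is a fibre bundle over $\mathcal X$. Its fibre over $kP$ is $\{kvk'^{-1}:v\in K_L\}$, and at such a point the Levi component is $v\ell_k$. Give $\mathcal Y$ the measure obtained by integrating the volume of the fibres over $\mathcal X$.

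Let $T$ be the derivative of $ug$ at $x$. A pair $(\zeta u,\dot x)$, with $\zeta\in\mathfrak k$, is tangent to $\mathcal Y$ exactly when $\zeta\cdot x=(I-T)\dot x$. The kernel of $\zeta\mapsto\zeta\cdot x$ corresponds to the tangent space of the fibre, and this map is an isometry on the orthogonal complement of its kernel. So the projection $\mathcal Y\to K$ has Jacobian $|\det(I-T)|$. Finally, $T$ has the same eigenvalues as $\Ad(v\ell_k)|_{\bar\fn_P}$. The area formula gives the result.
\end{proof}

\subsection{The formula}

Call $g\in G$ \emph{good} if $H(gk)$ is generic for almost every $k$. Haar measure on $G$ gives zero mass to the preimage under $H$ of a hyperplane. By Fubini's theorem almost every $g$ is good, so good elements are dense.

\begin{theorem}\label{formula}
Let $g$ be good, let $\Theta$ be a virtual character, and let $f$ be a locally bounded $W$-invariant Borel function on $\fa$. Then
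\begin{equation}\label{general}
\int_K\Theta(kg)f(\lambda(kg))\,dk=\int\avg J^+_\Theta(z,t)\Bigl(\int f\,d\Lambda_z(C_0,t)\Bigr)d\omega_g(t).
\end{equation}
In particular,
\begin{equation}\label{law}
\int_Kf(\lambda(kg))\,dk=\int_K\avg\Bigl(\int f\,d\Lambda_z\bigl(C_0,H(gk)\bigr)\Bigr)dk .
\end{equation}
\end{theorem}

\begin{proof}
Formula~\eqref{law} is the case $\Theta=1$. We prove~\eqref{general} by induction on the number of simple roots. Write its left side as $\sum_LI_L(f)$, where $L$ runs over the standard Levi factors and $I_L(f)$ is the integral over the set $\{k:\lambda(kg)\in\fa_L^+\}$.

\emph{Step 1: reduction to $L$.} Let $L\ne G$. If $\gamma$ fixes $x\in G/P$, then $\gamma$ and $\ell(\gamma,x)$ have the same eigenvalues in every representation of $\bG$. Hence $\Theta(\gamma)=\Theta(\ell(\gamma,x))$, and $\lambda(\gamma)$ is $W$-conjugate to $\lambda_L(\ell(\gamma,x))$. The point $x$ is attracting exactly when all roots of $N_P$ are positive on $\lambda_L(\ell(\gamma,x))$. By (F3), the number of fixed points with $\lambda_L(\ell(\gamma,x))\in\fa_L^+$ is one if $\lambda(\gamma)\in\fa_L^+$, and zero otherwise.

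At these points all eigenvalues on $\bar\fn_P$ have modulus less than $1$, so the determinant in Lemma~\ref{crossing} is \emph{positive}. We may drop the absolute value and absorb the determinant in
\[
\Theta_L(\ell):=\Theta(\ell)\det\bigl(I-\Ad(\ell)|_{\bar\fn_P}\bigr),
\]
which is a virtual character of $L$. Put $x_k:=H(gk)_L$, and $f_L:=f\cdot\one_{\fa_L^+}$. When $\lambda_L(v\ell_k)$ lies in $\fa_L$, it equals $x_k$. So Lemma~\ref{crossing}, extended by linearity, gives
\[
I_L(f)=\int_Kf_L(x_k)\int_{K_L}\Theta_L(v\ell_k)\,\one_{\fa_L}\bigl(\lambda_L(v\ell_k)\bigr)\,dv\,dk .
\]

\emph{Step 2: the induction hypothesis.} By~\eqref{trans}, $\ell_k$ is good in $L$ for almost every $k$. Apply~\eqref{general} in $L$ to the function $\one_{\fa_L}$. By genericity, the measure of Definition~\ref{kernel} for $L$ gives $\fa_L$ the mass $c^z_{\fa_L}(C_0,t)$.

The numerator of $\Theta_L$ in $L$ is $e^{\ip{\rho^L-\rho}{t}}J_\Theta(z,t)$, because $\bar\fn$ is the direct sum of $\bar\fn_P$ and the corresponding algebra of $L$. Since $\rho-\rho^L\in\fa_L$, its $L$-dominant terms come from the exponents of $J_\Theta$ that lie in $C_0^L$. Using~\eqref{trans} and Lemma~\ref{numerator}(1), we get
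\begin{equation}\label{IL}
I_L(f)=\sum_{w:\,wC_0\subset C_0^L}\int\avg J_\Theta^{wC_0}(z,t)\,c^z_{\fa_L}(C_0,t)\,f_L(t_L)\,d\omega_g(t).
\end{equation}

\emph{Step 3: unfolding.} In the term $w$ of~\eqref{IL}, replace $(z,t)$ by $(wz,wt)$, as (F2) allows. Put $\Phi=w^{-1}\fa_L^+$ and $X=w^{-1}\fa_L$. Then:
\begin{itemize}
\item $f_L((wt)_L)=f(t_X)\one_\Phi(t_X)$.
\item $c^{wz}_{\fa_L}(C_0,wt)=c^{wz}_{\fa_L}(wC_0,wt)=c^z_X(C_0,t)$, since $C_0$ and $wC_0$ lie in the same $\cH_{\fa_L}$-chamber.
\item No hyperplane containing $\Phi$ separates $C_0$ from $w^{-1}C_0$, and $\Phi$ lies in the closure of $w^{-1}C_0$. So for $t_X\in\Phi$, the sign in Lemma~\ref{numerator}(3) is $\sigma_z(C_0,t_X)$.
\end{itemize}
Every face of the arrangement $\cH$ is $W$-conjugate to a unique cone $\fa_L^+$. The elements of $W$ that carry it there form a coset of the Weyl group of $L$, and exactly one of them satisfies $wC_0\subset C_0^L$. So $(L,w)\mapsto\Phi$ is a bijection onto the faces. For generic $t$ and each flat $X$, exactly one face spanning $X$ contains $t_X$. Therefore
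\begin{equation}\label{proper}
\sum_{L\ne G}I_L(f)=\int\avg J_\Theta^+(z,t)\sum_{X\ne\fa_G}\sigma_z(C_0,t_X)\,c^z_X(C_0,t)\,f(t_X)\,d\omega_g(t).
\end{equation}

\emph{Step 4: the elliptic term.} Take $f=1$ and subtract~\eqref{proper} from Lemma~\ref{numerator}(2). As $\Lambda_z(C_0,t)$ has total mass $1$,
\[
I_G(1)=\int\avg J^+_\Theta(z,t)\,c^z_{\fa_G}(C_0,t)\,d\omega_g(t).
\]
Let $x=H(g)_G$. On the set defining $I_G$ we have $\lambda(kg)=x$, and $t_G=x$ on the support of $\omega_g$. So $I_G(f)=f(x)I_G(1)$ is the term $X=\fa_G$ missing from~\eqref{proper}. When there are no roots, this step alone proves~\eqref{general}, which starts the induction.
\end{proof}

\begin{remark}\label{thouless}
For $G=\SL_2(\R)$, Theorem~\ref{formula} is a form of the Thouless relation for the winding family $R_\theta g$. Let $g=\mathrm{diag}(e^s,e^{-s})$. The equation $\zeta+\zeta^{-1}=(q+q^{-1})\cosh s$ defines a holomorphic function $\zeta(q)$ from the unit disc to itself, with $\zeta(0)=0$. At $q=e^{i\theta}$, the real and imaginary parts of $-\log\zeta$ are the Lyapunov exponent and, up to sign, the rotation angle of $R_\theta g$. The mean value property of $\zeta^j/(\zeta^{-1}-\zeta)$ gives, for the character $\Theta_j$ of dimension $j$,
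\[
\int_{\text{elliptic}}\Theta_j(R_\theta g)\,d\theta=2\int_{\text{hyperbolic}}\frac{\zeta^j}{\zeta^{-1}-\zeta}\,d\theta .
\]
This is Step 4, and it accounts for the mass $2\delta_0$ in~\eqref{rank1}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
Both sides of~\eqref{mainineq} are continuous in $g$, so we may assume that $g$ is good. Let $f(x)=\max_wh(wx)$. By~\eqref{law}, the left side minus the right side equals
\[
\int\avg e^{\ip\rho t}\Bigl[\int f\,d\Lambda_z(C_0,t)-h(t)\Bigr]d\omega_g(t).
\]
Replace $(z,t)$ by $(w^{-1}z,w^{-1}t)$ and average over $w\in W$. By (F2) and the invariance of $f$, it suffices to show that
\[
\sum_{w\in W}e^{\ip{w\rho}{t}}\Bigl[\int f\,d\Lambda_z(wC_0,t)-h(w^{-1}t)\Bigr]\ge0
\]
for every $z\in F$ and every generic $t$.

Let $U\subset W$ be the reflection group of $\cR_z$, and split the sum into cosets $Uw_0$. The sum over $Uw_0$ is the quantity $S(\xi)$ of Proposition~\ref{positivity}, for the $\cR_z$-chamber $D$ containing $w_0C_0$, the point $\xi=w_0\rho\in D$, and the concave function $h\circ w_0^{-1}$. It is therefore nonnegative.
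\end{proof}

\section{Applications}\label{applications}

\subsection{Mean and random exponents}

We first recall Furstenberg's formula in our setting.

\begin{lemma}\label{furstenberg}
Under Assumptions~\ref{A1}--\ref{A3}, $\br(\mu)=\int_G\int_KH(gk)\,dk\,d\mu(g)$.
\end{lemma}

\begin{proof}
Let $k_0$ be Haar distributed and independent of the $g_i$. Define $k_i\in K$ by $g_ik_{i-1}\in k_iAN$. Then $H(g_n\cdots g_1k_0)=\sum_{i\le n}H(g_ik_{i-1})$. By Assumption~\ref{A2}, $k_i$ is Haar distributed and independent of the first $i$ summands. So the summands are independent and identically distributed, and $\frac1nH(g_n\cdots g_1k_0)$ converges almost surely to the stated integral.

Let $(\pi,V)$ be irreducible with highest restricted weight $\chi$, and let $v$ be a unit vector fixed by $N$. For a norm that makes $\pi(K)$ unitary and $\pi(A)$ self-adjoint, $\|\pi(g)v\|=e^{\ip{\chi}{H(g)}}$ and $\|\pi(g)\|=e^{\ip{\chi}{\kappa(g)}}$. By Oseledets' theorem, almost surely all vectors outside a proper subspace grow under $\pi(g_n\cdots g_1)$ at the rate $\ip{\chi}{\br(\mu)}$. The image of each component of $K$ under $k\mapsto\pi(k)v$ spans $V$, and this map is analytic. So $\pi(k_0)v$ almost surely avoids that subspace. Thus the two sides of the formula have the same product with $\chi$. These weights $\chi$ span $\fa$.
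\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
Let $h\le\varphi$ be affine with $h(\br(\mu))=\varphi(\br(\mu))$. Since $\varphi$ is $W$-invariant, $\varphi(x)\ge\max_wh(wx)$. By Assumption~\ref{A2}, Theorem~\ref{main} and Lemma~\ref{furstenberg},
\[
\int\varphi(\lambda(g))\,d\mu=\iint\varphi(\lambda(kg))\,dk\,d\mu\ge\iint h(H(gk))\,dk\,d\mu=\varphi(\br(\mu)).
\]
For the last assertion take $\varphi(x)=\max_w\ip{\chi}{wx}$, which equals $\ip\chi x$ on $\overline{C_0}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{reps}]
List the restricted weights $\chi_1,\dots,\chi_d$ of $\pi$ with multiplicity. The logarithms of the moduli of the eigenvalues of $\pi(g)$ are the numbers $\ip{\chi_i}{\lambda(g)}$. The random exponents of $\pi_*\mu$ are the numbers $\ip{\chi_i}{\br(\mu)}$. Apply Theorem~\ref{random} to the convex $W$-invariant function $\varphi(x)=\max_{|I|=j}\sum_{i\in I}\ip{\chi_i}{x}$.
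\end{proof}

\subsection{A martingale coupling}

\begin{proof}[Proof of Corollary~\ref{coupling}]
Let $\nu$ be the law of $H(gk)$. Let $\mathcal M$ be the set of probability measures on $\fa$ whose image under the folding map $\fa\to\overline{C_0}$ is the law of $\lambda(kg)$. This set is convex and weakly compact. For concave $h$, the maximum of $\int h\,d\eta$ over $\eta\in\mathcal M$ is the left side of~\eqref{mainineq}, so it is at least $\int h\,d\nu$.

The concave functions form a convex set, and $\int h\,d(\eta-\nu)$ is affine in each of $h$ and $\eta$ and continuous in $\eta$. By the minimax theorem, a single $\eta\in\mathcal M$ satisfies $\int h\,d\eta\ge\int h\,d\nu$ for all concave $h$. By Strassen's theorem~\cite{St}, this is equivalent to the existence of $Y,Z$ with laws $\eta,\nu$ and $\mathbb E[Z\mid Y]=Y$.
\end{proof}

\subsection{Groups of rank one}

\begin{proof}[Proof of Proposition~\ref{rankone}]
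By continuity we may assume that $g$ is good. The only hyperplane is $\{0\}$, and $\varepsilon_z(\{0\})=(-1)^{\dim\fn}\det(\Ad z|_\fn)$. As a module over $F$, $\mathfrak k$ is isomorphic to $\mathfrak m\oplus\fn$, and $F$ acts trivially on $\mathfrak m$. Since $K$ is connected, $\det(\Ad z|_\fn)=\det(\Ad z|_{\mathfrak k})=1$. Also $\dim G/K=\dim\fn+1$.

If $\dim G/K$ is even, then $\cR_z=\cH$ for all $z$. By~\eqref{rank1}, the integral of $|x|$ against $\Lambda_z(C_0,t)$ equals $t$, for either sign of $t$. If $\dim G/K$ is odd, then $\cR_z=\emptyset$ and $\Lambda_z(C_0,t)=\delta_t$. In both cases~\eqref{law} gives the claim.
\end{proof}

\section{Appendix: facts about characters}

Let $(\pi,V)$ be an irreducible algebraic representation of $\bG(\C)$, with character $\Theta$. The space $V^N$ of $N$-fixed vectors is irreducible under the centralizer $\mathbf Z$ of $\mathbf A$, and $\mathbf A$ acts on it by the highest restricted weight $\chi$. Since $M^0A$ is Zariski dense in $\mathbf Z$, the space $V^N$ is irreducible under $M^0$.

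The first lemma is the Cartan--Helgason theorem~\cite[Chapter V]{He}. We include the proof because $G$ need not be connected.

\begin{lemma}\label{spherical}
If $M$ acts trivially on $V^N$, then $\int_K\Theta(kg)\,dk=\int_Ke^{\ip{\chi}{H(gk)}}\,dk$ for all $g\in G$. Otherwise $\int_K\Theta(kg)\,dk=0$.
\end{lemma}

\begin{proof}
Let $p=\int_K\pi(k)\,dk$, so that the integral is $\tr(p\pi(g)p)$. Since $G=KAN$ is Zariski dense, $\pi(K)V^N$ spans $V$. Hence $pV=pV^N=p\,(V^N)^M$. This vanishes if $M$ acts nontrivially on $V^N$.

Otherwise $V^N=\C v$ and $pV=\C pv$. Choose an inner product for which $\pi(x)^*=\pi(\theta x)^{-1}$, where $\theta$ is the Cartan involution. Almost every $k\in K$ has the form $\bar nman$ with $\bar n\in\theta N$, and then $\ip{\pi(k)v}{v}=\chi(a)\|v\|^2>0$. So $pv\ne0$. Finally, $p\pi(gk)v=e^{\ip{\chi}{H(gk)}}pv$. Integrating over $k$ gives the eigenvalue of $p\pi(g)$ on $pv$.
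\end{proof}

\begin{lemma}\label{kostant}
No exponent of $J_\Theta$ lies on a root hyperplane. Moreover, $J^+_\Theta(z,t)=\chi(z)e^{\ip{\chi+\rho}{t}}$ if $M^0$ acts trivially on $V^N$, and $J_\Theta^+=0$ otherwise.
\end{lemma}

\begin{proof}
Let $\mathfrak t$ be maximal abelian in $\mathfrak m$. Let $\Delta$ be the set of roots of $\fg_\C$ with respect to $\mathfrak t\oplus\fa$, and $\Delta_M$ the subset of those vanishing on $\fa$. Choose positive roots $\Delta^+$ compatible with $C_0$. Their half sum is $\rho_\Delta=\rho_M+\rho$, where $\rho_M$ is the half sum for $\Delta_M^+$ and $\rho$ is extended by zero on $\mathfrak t$. Let $\varpi$ be the highest weight of $V$.

By Weyl's character formula, in the form given by Kostant~\cite{Ko}, the function $\Theta\cdot\det(I-\Ad|_{\bar\fn})$ on $\mathbf Z$ is a signed sum of irreducible characters. Their highest weights are $\eta-\rho_\Delta$, where $\eta$ runs over the $\Delta_M$-dominant conjugates of $\varpi+\rho_\Delta$ under the Weyl group of $\Delta$. The term $\eta=\varpi+\rho_\Delta$ is the character of $V^N$, with a plus sign.

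Integration over $M^0$ keeps only the terms on which $M^0$ acts trivially. For these, $\eta=\rho_M+\xi$, where $\xi$ vanishes on $\mathfrak t$ and is the corresponding exponent of $J_\Theta$. The weight $\eta$ is regular and integral, and $\ip{\eta}{\beta^\vee}=1$ for every simple root $\beta$ of $\Delta_M^+$. So these roots $\beta$ are also simple for the positive system $\Delta(\eta)=\{\delta\in\Delta:\ip\eta\delta>0\}$. It follows that $\Delta(\eta)\setminus\Delta_M$ is invariant under the Weyl group of $\Delta_M$.

For $\delta\in\Delta(\eta)\setminus\Delta_M$, let $\bar\delta$ be the mean of its orbit under that group. Then $\bar\delta$ is orthogonal to $\rho_M$ and agrees with $\delta$ on $\fa$, so
\[
\ip{\xi}{\delta|_\fa}=\ip{\eta}{\bar\delta}>0 .
\]
Hence $\xi$ lies on no root hyperplane, and $\Delta(\eta)$ consists of $\Delta_M^+$ and the roots whose restriction is positive on $\xi$. In particular, $\xi\in C_0$ if and only if $\Delta(\eta)=\Delta^+$, that is, if and only if $\eta=\varpi+\rho_\Delta$.
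\end{proof}

\end{document}
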